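\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{genus_question}{Genus Question}
\newtheorem*{main_theorem}{Genus Threshold Theorem~\ref{theorem:main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{density_model}{Definition}

\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\Var}{Var}
\def\LL{\mathcal L}
\def\BB{\mathcal B}

\begin{document}

\title{Random groups have a sharp genus threshold for surface subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In a random $k$-generator group at density $0<D<1/2$ and length $n$, the least genus of a surface subgroup is asymptotic to $(1-2D)\log(2k-1)\,n/(4\log n)$ if $n$ is even, and to twice this if $n$ is odd. Every genus above the threshold occurs quasiconvexly.
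\end{abstract}

\maketitle

\section{Introduction}

Gromov asked whether every one-ended hyperbolic group contains the fundamental group of a closed hyperbolic surface. Calegari and Walker \cite{CW} proved that random groups do. Their theorem invites a quantitative question, in which $S_g$ denotes the closed orientable surface of genus $g$.

\begin{genus_question}
For which $g$ does a random group contain $\pi_1(S_g)$, and how many such subgroups does it contain?
\end{genus_question}

We answer the first half of this question asymptotically, and the second half on the scale at which the subgroups first appear. In brief:
\begin{enumerate}
\item below an explicit threshold there are \emph{no} surface subgroups;
\item above it, \emph{every} genus is realized by a quasiconvex subgroup; and
\item near the threshold, the \emph{number} of subgroups is given by a simple formula, up to a subexponential factor.
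\end{enumerate}

\begin{density_model}[Density model, \cite{Gromov}, \S~9]
Fix $k\ge2$ and $0<D<1/2$, and put $q=2k-1$. Let $W_n$ be the set of cyclically reduced words of length $n$ in the free group $F_k$ on $x_1,\dots,x_k$. A \emph{random group} at density $D$ and length $n$ is
$$G=\langle x_1,\dots,x_k\mid r_1,\dots,r_R\rangle,\qquad R=\lfloor q^{Dn}\rfloor,$$
where the $r_i$ are independent and uniform in $W_n$. An event holds \emph{with overwhelming probability} if its probability tends to $1$ as $n\to\infty$.
\end{density_model}

The main theorem of \cite{CW} provides quasiconvex surface subgroups of genus $O(n)$, on the order of $e^{n^c}$ of them, and the genus can be taken to be $o(n)$ when $k=2$. Calegari and Walker conjectured (\cite{CW}, Rmk.~6.4.4) that the least genus has order $n/\log n$, on the evidence of their computation of the stable commutator length of a random word \cite{CWrigid}. Their construction was later adapted to produce $3$-manifold groups \cite{CWilton} and reflection groups \cite{Calegari}. In the opposite direction, Massalha \cite{Massalha} proved that all solutions in $G$ of a fixed system of equations lift to $F_k$; for $D<1/16$ see Kharlampovich--Sklinos \cite{KS}. This excludes any \emph{fixed} genus. Tsai \cite{Tsai} excludes closed surface diagrams of bounded complexity.

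Put $\nu=1$ if $n$ is even and $\nu=2$ if $n$ is odd, and define
$$g_0=\nu\cdot\frac{(1-2D)\log(2k-1)}{4}\cdot\frac{n}{\log n},\qquad\text{so that}\qquad n^{2g_0}=q^{\nu(1/2-D)n}.$$

\begin{main_theorem}
Fix $k\ge2$, $0<D<1/2$ and $\epsilon,C>0$. With overwhelming probability the following hold for all $g$ simultaneously.
\begin{enumerate}
\item If $g\le(1-\epsilon)g_0$, every homomorphism $\pi_1(S_g)\to G$ lifts to $F_k$.
\item If $g\ge(1+\epsilon)g_0$, then $G$ has a quasiconvex, homologically essential subgroup isomorphic to $\pi_1(S_g)$.
\item If $(1+\epsilon)g_0\le g\le Cn/\log n$, the number of conjugacy classes of subgroups isomorphic to $\pi_1(S_g)$ lies between $n^{2(g-g_0)}e^{-\epsilon n}$ and $n^{2(g-g_0)}e^{\epsilon n}$. So does the number of quasiconvex ones.
\end{enumerate}
\end{main_theorem}

This proves the conjecture on the least genus, and identifies the constant. Part (3) can be compared with the theorem of Kahn--Markovic \cite{KM} that a fixed closed hyperbolic $3$-manifold group has $g^{2g+o(g)}$ conjugacy classes of surface subgroups of genus at most $g$.

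The value of $g_0$ is easy to guess. There are roughly $n^{2g}$ ways to glue an $n$-gon into a surface of genus $g$. A random word fits a given gluing with probability about $q^{-n/2}$, and there are $q^{Dn}$ relators to try. When $n$ is odd one needs two polygons. The guess could fail in two ways: the gluings might be concentrated on too few words, or one might save genus by using the same relator on several polygons. Both are questions about gluings in which every letter is used twice, and we settle them with two counting theorems for words in a free group, the Twin Gluing Theorem~\ref{theorem:twin} and the Double Reading Theorem~\ref{theorem:double}.

\medskip

Three remarks will place the proof.

First: from \cite{CW} we take the idea of building surfaces whose $1$-skeleta are trivalent with long edges, and the strategy of certifying injectivity by examining van Kampen diagrams with boundedly many faces. We do not use the Thin Fatgraph Theorem or the bead decomposition. Rather than glue up a given relator, we choose the surface first and then look for its faces among the relators.

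Second: Lemma~\ref{lemma:matching} is a version, with many short pieces, of the basic estimate of Gromov and Ollivier \cite{Ollivier_sharp}. The quotient graphs of \S~\ref{section:counting} are akin to the pushouts of Louder--Wilton \cite{LW}, and the unfolding of cut vertices there goes back to Whitehead \cite{Whitehead}.

Third: our construction needs exponentially many relators. We do not determine the threshold in the few relators model.

\section{Background}

\subsection{Conventions}

The letters $k,D,C,M$ denote fixed constants, and $n$ is large. All asymptotic estimates are uniform in the remaining parameters. We have $q^n\le|W_n|\le2q^n$. With overwhelming probability the relators are distinct and none is a proper power, so it makes no difference whether one samples words or cyclic words. We write $K$ for the presentation complex, and $X$ for the Cayley graph.

A graph is \emph{labeled} if its oriented edges carry letters $x_i^{\pm1}$, with inverse letters on reversed edges. It is \emph{folded} if the edges leaving each vertex have distinct labels. A path is \emph{immersed} if it does not backtrack. A connected graph of rank $b\ge2$ with no vertex of valence one is cut by its vertices of valence at least three into at most $3(b-1)$ \emph{arcs}. A circle counts as one arc.

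Two elementary estimates are used throughout.
\begin{itemize}
\item A list of $o(n)$ positive integers with sum $O(n)$ can be chosen in $e^{o(n)}$ ways, and its product is $e^{o(n)}$.
\item Order the letters of $s$ reduced words, word by word and from left to right. If all but $c$ of the letters are prescribed functions of earlier letters, there are at most $2^sq^c$ possibilities for the words.
\end{itemize}

\subsection{Surface diagrams}

A \emph{surface diagram} is a closed connected oriented surface made by gluing the sides of $m\ge1$ polygons in pairs, where each polygon is labeled by a relator (from a base vertex, in either direction) and glued sides have matching labels. It comes with a map to $K$. The side carrying the $x$th letter of $r_i$ has \emph{position} $(i,x)$. The diagram is \emph{reduced} if glued sides never have the same position. Since relators are cyclically reduced, the $1$-skeleton has no vertex of valence one.

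\begin{lemma}[Diagrams exist]\label{lemma:diagram}
Let $\psi:\pi_1(S_g)\to G$ be a homomorphism. Either $\psi$ lifts to $F_k$, or there is a reduced surface diagram of genus at most $g$. If $\psi$ is injective and $g\ge2$, it is induced up to conjugacy by a reduced surface diagram of genus $g$.
\end{lemma}

\begin{proof}
By transversality, $\psi$ is induced by a map of the following kind. Finitely many disjoint disks map onto $2$-cells, disjoint bands (joining sides of the disks, or closed) map onto edges, and everything else maps to the vertex. Choose such a map with the fewest disks. If there are none, $\psi$ lifts.

Suppose a band joins two sides with the same position. Together with the two disks at its ends it forms a disk whose boundary word is freely trivial. We can map this disk into the $1$-skeleton instead without changing $\psi$, contrary to minimality. So let $U$ be the union of the disks and bands. Any component of $U$ containing a disk becomes a reduced diagram of genus at most $g$ when its boundary is capped off.

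If $\psi$ is injective, each curve of $\partial U$ bounds a disk in $S_g$. So one of the pieces into which $\partial U$ cuts $S_g$ has a union of disks as its complement. This piece is not an annulus and does not map to a point, so it is a component of $U$ containing a disk. It gives the required diagram.
\end{proof}

\subsection{Cellulations}

A \emph{cellulation} is a cell structure on a closed connected surface, orientable or not. Its \emph{Euler genus} is $2-\chi$. The following bound is standard.

\begin{lemma}[Counting cellulations]\label{lemma:cellulations}
Up to isomorphism there are at most $C_0^EE^u$ cellulations with $E$ edges and Euler genus $u$, where $C_0$ is an absolute constant.
\end{lemma}

\begin{proof}
Delete the edges dual to a spanning tree of the dual graph. What remains has one face and a $1$-skeleton of rank $u\le E$, and the deleted edges are noncrossing chords of the face. Cutting $u$ edges at their midpoints leaves a plane tree with at most $2E$ edges. The tree, the set of $2u$ new leaves and the chords have $e^{O(E)}$ possibilities. The leaves can be paired, with or without twists, in at most $(4u)^u$ ways.
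\end{proof}

\subsection{Small cancellation in random groups}

Put $\theta=(1-2D)/2$. We quote the following result. The first two assertions are Thm.~2 and its corollary on $\delta$ in \cite{Ollivier_small} (see also \cite{CW}, \S~6.1), and the last is from \cite{Gromov}, \S~9.

\begin{theorem}[Gromov, Ollivier]\label{theorem:ollivier}
With overwhelming probability, every reduced van Kampen diagram with $m$ faces has boundary length at least $\theta mn$; triangles in $X$ are $\delta$-slim for $\delta=C_Dn$, where $C_D$ is an integer depending only on $D$; and $K$ is aspherical.
\end{theorem}

We also need an estimate that tolerates many short pieces. Fix a nonempty finite set of words $\LL$, independent of the relators, and put $A=14/\log q$. A \emph{matching} on a finite set $P$ of polygons labeled by relators is a family of boundary subpaths, no two sharing a side, of which some are \emph{paired} and the rest are \emph{single}. Suitably oriented, paired paths have the same label and single paths have labels in $\LL$. We require that corresponding sides of paired paths never have the same position. A pair of paths of length $l$ has \emph{weight} $l-A\log n$, and a single path of length $l$ has weight $l-A\log n-\log_q|\LL|$.

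\begin{lemma}[Matching]\label{lemma:matching}
Fix $\eta>0$. With probability $1-O(q^{-\eta n})$, uniformly in $\LL$, every matching with $|P|\le n^2$ has total weight at most $(D+\eta)n|P|$. The same holds if we use only a fixed subset of the relators.
\end{lemma}

\begin{proof}
List the relators occurring in $P$ by decreasing multiplicity $m_1\ge\dots\ge m_s$, and order the positions accordingly. Call a side \emph{determined} if it lies on a single path, or is the later of two corresponding sides in a pair. The \emph{score} of a polygon is its number of determined sides, minus $(A/2)\log n$ for each path on it, minus a further $\log_q|\LL|$ for each single path on it. Let $\kappa_j$ be the best score of a polygon labeled by the $j$th relator in the list. The total weight is at most $\sum m_j\kappa_j$. If it exceeds $(D+\eta)n\sum m_j$, then summation by parts gives a $t$ with
$$\kappa_1+\dots+\kappa_t>(D+\eta)nt.$$

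Fix $t$. There are at most $R^t$ choices of indices for the first $t$ relators. For each of them, record the paths on a best polygon. A paired path is recorded by its start and length, and by the place in the list, the start and the direction of its partner; there are at most $2n^5$ possibilities. For a single path there are at most $2n^2|\LL|$.

Given the records, each determined letter of these $t$ polygons is a prescribed function of earlier letters. So the probability that the chosen relators fit is at most $2^tq^{-(D+\eta)nt}$, times $n^{-7}$ for each recorded path, times $|\LL|^{-1}$ for each single one. Since $(2n^5+2n^2)n^{-7}\le1/2$, summing over all records contributes a factor at most $2^t$. The total probability is at most $\sum_{t\ge1}(4q^{-\eta n})^t$.
\end{proof}

\section{Counting gluings}\label{section:counting}

This section is pure combinatorics in the free group. Both theorems estimate the cost of the identifications among the letters of a word in terms of the topology of a quotient graph.

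\subsection{Twin gluings}

\begin{definition}
Fix at most $M$ based oriented circles, each subdivided into at most $n$ edges. Over each circle take two polygons, called \emph{twins}, with boundaries identified with that circle. A \emph{twin gluing} is a way of gluing all the sides in pairs, such that glued sides match for some labeling of the circles by cyclically reduced words.
\end{definition}

A twin gluing yields a closed surface, possibly disconnected or nonorientable, with a $1$-skeleton $Y$. Making the same identifications among the edges of the circles yields a graph $\Gamma$, which is a quotient of $Y$. Because a labeling exists, no edge is identified with its reverse, and neither graph has a vertex of valence one.

\begin{theorem}[Twin Gluing]\label{theorem:twin}
Let $B\le Cn/\log n$. A twin gluing with $-\chi(Y)=B$ and $-\chi(\Gamma)=\rho$ has $0\le2\rho\le B$. The number of such gluings is at most $n^{B-\rho}e^{o(n)}$.
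\end{theorem}

\begin{proof}
A \emph{flag} is a side of a polygon together with one of its endpoints. There are four free involutions on the flags: $\sigma_0$ changes the endpoint, $\sigma_1$ changes the side at a corner, $\sigma_2$ passes to the glued side, and $\sigma_3$ passes to the twin polygon. Both $\sigma_2$ and $\sigma_3$ commute with $\sigma_0$, and $\sigma_3$ commutes with $\sigma_1$. The gluing is determined by the isomorphism type of this structure and one base flag in each polygon. The base flags have polynomially many possibilities, so it suffices to count isomorphism types.

Take a triangle for each flag, and glue the triangles according to $\sigma_1,\sigma_2,\sigma_3$. We obtain the barycentric subdivision of a cell structure on a closed surface $\Sigma$, which can be pictured as the union of the vertex links of a $3$-dimensional thickening. Its cells are as follows.
\begin{itemize}
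\item The faces are the $\langle\sigma_1,\sigma_2\rangle$-orbits. There is one $d$-gon for each vertex of $Y$ of valence $d$.
\item The edges are the $\langle\sigma_1,\sigma_3\rangle$-orbits, that is, the vertices of the circles. These are as numerous as the edges of $Y$.
\item The vertices are the $\langle\sigma_2,\sigma_3\rangle$-orbits, that is, the half-edges of $\Gamma$.
\end{itemize}
There is one component $\Sigma_v$ for each vertex $v$ of $\Gamma$. Hence $\chi(\Sigma)=2E(\Gamma)-B$, and the sum $u$ of the Euler genera of the components is
\begin{equation}\label{equation:euler}
u=2V(\Gamma)-\chi(\Sigma)=B-2\rho.
\end{equation}
This proves $2\rho\le B$, and $\rho\ge0$ because $\Gamma$ has no vertex of valence one.

Call $v$ \emph{plain} if every face of $\Sigma_v$ is a bigon. In this case $\chi(\Sigma_v)$ equals the number of vertices of $\Sigma_v$, which is the valence of $v$. So $v$ has valence two and $\Sigma_v$ is a sphere. On its flags, $\sigma_1$ commutes with $\sigma_2$ and $\sigma_3$ and exchanges the two vertices. \emph{Mark} every vertex that is not plain, and one vertex in each component of $\Gamma$ that has only plain vertices. Then $\Gamma$ is a subdivision of a graph $\Gamma'$ on the marked vertices.

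For each marked $v$, collapse every maximal strip of bigons in $\Sigma_v$ to one edge; if $v$ is plain, use the sphere with one edge. Since $\sum(d-2)=2B$ over the vertices of $Y$, the faces that are not bigons have at most $6B$ sides in all. So the collapsed cellulations have at most $N=3B+M$ edges in all. The whole structure can be rebuilt from the following data.

(i) The list of collapsed cellulations, in the breadth-first order of a spanning forest of $\Gamma'$. By Lemma~\ref{lemma:cellulations} there are at most $e^{O(N)}n^u$ possibilities.

(ii) The pairing of their vertices by the edges of $\Gamma'$. To give the pairs in the forest, it is enough to say of each vertex whether it leads to a parent, a child, or neither; this has $e^{O(N)}$ possibilities. At most $\rho+M$ pairs remain, and they have at most $(2N)^{\rho+M}\le n^{\rho+M}$ possibilities.

(iii) The widths of the collapsed strips and the lengths of the edges of $\Gamma'$. These have $e^{o(n)}$ possibilities.

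(iv) For each edge of $\Gamma'$, the bijection $\sigma_0\sigma_1\sigma_0\cdots\sigma_0$ between the flags at its two ends. This commutes with $\sigma_2$ and $\sigma_3$, so it is determined by the image of one flag. There are $O(N)$ edges and $O(n)$ flags, so there are $e^{o(n)}$ possibilities.

As $N=o(n)$, the total is $n^{u+\rho}e^{o(n)}$. Now use \eqref{equation:euler}.
\end{proof}

\subsection{Words that cover a graph twice}

Say that $r\in W_n$ has a \emph{double reading} of size $(c,b)$ if it labels a closed path that crosses every edge at least twice, in some connected labeled graph with $c$ edges and rank $b$. The graph need not be folded, and its valences need not be bounded.

\begin{theorem}[Double Reading]\label{theorem:double}
Let $b\le Cn/\log n$. At most $q^{n-c}n^be^{o(n)}$ words in $W_n$ have a double reading of size $(c,b)$.
\end{theorem}

The difficulty is that a path through vertices of high valence is expensive to describe. We first optimize the graph. After that, the letters saved on the third and later crossings of edges pay for the description.

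\begin{proof}
Put $t=\lfloor\sqrt{\log n}\rfloor$ and $N=\lceil3Ctn/\log n\rceil$. Note that $N\log\log n=o(n)$ and $tN=O(n)$.

A \emph{template} is a connected unlabeled graph $\Gamma$ with a based closed path of at most $N$ steps, which may backtrack, and which crosses each edge $e$ a number $j_e$ of times with $2\le j_e\le t$. A single point is allowed. A \emph{placement} of the template in $r$ assigns to the steps disjoint nonempty subwords of $r$, in order, so that the subwords for two crossings of one edge are equal or inverse according to their directions. Let $\ell_e$ be their common length. The \emph{value} of the placement is
$$\Phi=q^{\sum\ell_e}\,n^{-\rk\Gamma}.$$
We can contract edges of a template, forgetting their subwords. This never increases the rank.

Suppose $r$ has a double reading of size $(c,b)$. The path is immersed, so the graph has at most $3b$ arcs, and after a cyclic permutation of $r$ the path is a concatenation of arcs. The arcs crossed more than $t$ times have total length at most $n/t$. Contracting them gives a placement of value at least $q^{c-n/t}n^{-b}$. It therefore suffices to show, for every $\Phi_0$, that
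\begin{equation}\label{equation:value}
\#\{r\in W_n: r\text{ has a placement of value at least }\Phi_0\}\le q^n\Phi_0^{-1}e^{o(n)}.
\end{equation}

Put $w_e=j_e-2$. For a vertex $v$, let $d_v$ be its valence, let $J_v$ be the number of steps leaving it, and put $y_v=J_v-d_v$. Thus $y_v$ is half the sum of $w_e$ over the half-edges at $v$, and $\sum y_v=\sum w_e$.

\smallskip\noindent\emph{Step 1: optimal placements.}
Given $r$, choose a placement of greatest value, and among these one with $\sum w_e$ least. We claim:
\begin{enumerate}
\item[(a)] every subgraph $\Gamma'$ satisfies $n^{b_1(\Gamma')}\le q^{\ell(\Gamma')}$, where $\ell(\Gamma')=\sum_{e\subset\Gamma'}\ell_e$;
\item[(b)] $w_e\le y_v$ whenever $e$ is incident to $v$.
\end{enumerate}
If (a) failed, contracting the edges of $\Gamma'$ would raise the value.

For (b), consider the Whitehead graph $\mathrm{Wh}(v)$. Its vertices are the $d_v$ half-edges at $v$, and its edges are the $J_v$ turns that the closed path makes at $v$. It is connected, since otherwise we could split $v$ in two and lower the rank. Let $x$ be a half-edge of $e$ at $v$. We may assume $j_e\ge3$.

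Suppose that removing the point $x$ disconnects $\mathrm{Wh}(v)$. Divide the components into two nonempty families. This divides the crossings of $e$ into two nonempty families, and we route them over two parallel copies of $e$. The rank goes up by one, but $\mathrm{Wh}(v)$ is now disconnected, and splitting $v$ brings the rank down again. If one of the copies is crossed only once, contract it. The value has not decreased and $\sum w_e$ has, which is a contradiction.

So $\mathrm{Wh}(v)$ has no loop at $x$, and stays connected when $x$ and its $j_e$ edges are deleted. Hence $J_v-j_e\ge d_v-2$, which is (b).

\smallskip\noindent\emph{Step 2: the cost of high valence.}
We show that an optimal placement satisfies
\begin{equation}\label{equation:valence}
\prod_vd_v^{y_v}\le q^{\sum w_e\ell_e}e^{o(n)}.
\end{equation}
Call $v$ \emph{large} if $d_v>(\log n)^2$. Since $\sum y_v\le N$, the other vertices contribute $e^{o(n)}$ to the product. So assume there are large vertices. There are at most $N/(\log n)^2$ of them.

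Let $\tau$ be a spanning tree of greatest total weight $w(\tau)$. Delete at most $N/(\log n)^2$ of its edges so that each component contains exactly one large vertex. Each remaining edge is the first edge on the way from a unique non-large vertex to the large vertex of its component. By (b),
$$w(\tau)\le\sum_{v\text{ not large}}y_v+\frac{tN}{(\log n)^2},\qquad\text{so}\qquad\sum_{v\text{ large}}y_v\le\sum_{e\not\subset\tau}w_e+\frac{tN}{(\log n)^2}.$$
Let $\Gamma_i$ be the union of the edges with $w_e\ge i$. By maximality of $\tau$, its edges in $\Gamma_i$ form a maximal forest of $\Gamma_i$. Therefore $\sum_{e\not\subset\tau}w_e=\sum_{i\ge1}b_1(\Gamma_i)$. Using $d_v\le n$ and (a),
$$\prod_{v\text{ large}}d_v^{y_v}\le e^{o(n)}\prod_{i\ge1}n^{b_1(\Gamma_i)}\le e^{o(n)}\prod_{i\ge1}q^{\ell(\Gamma_i)}=e^{o(n)}q^{\sum w_e\ell_e}.$$

\smallskip\noindent\emph{Step 3: counting templates.}
We show that, summing over isomorphism types of templates,
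\begin{equation}\label{equation:templates}
\sum n^{-\rk\Gamma}\prod_vd_v^{-y_v}\le e^{O(N)}.
\end{equation}
The \emph{outline} of a template says of each step whether it follows an old edge, a new edge to a new vertex, or a new edge to an old vertex. It also lists the valences in order of first visit. Since $\sum d_v\le N$, there are $e^{O(N)}$ outlines.

Given an outline, build a path at random. When a new edge must end at an old vertex, choose the vertex $v$ with probability $d_v/n$. When an old edge must be followed from $v$, choose each existing half-edge at $v$ with probability $1/d_v$. Abort with the leftover probability, or if a prescribed valence is exceeded.

In a template with this outline, let $a_v$ steps leave $v$ by a new edge, and let $b_v$ steps return to $v$ by a new edge. Then $\sum b_v=\rk\Gamma$ and $a_v+b_v\ge d_v-1$. So the template is produced with probability
$$n^{-\rk\Gamma}\prod_vd_v^{\,b_v-(J_v-a_v)}\ge n^{-\rk\Gamma}\prod_vd_v^{-y_v-1}\ge2^{-N}n^{-\rk\Gamma}\prod_vd_v^{-y_v}.$$
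These probabilities sum to at most $1$, which proves \eqref{equation:templates}.

\smallskip\noindent\emph{Step 4: counting words.}
For a given template, the locations of the subwords have $e^{o(n)}$ possibilities. Once these are fixed, the number of words is at most
$$2q^{n-\sum(j_e-1)\ell_e}=2q^n\,\Phi^{-1}\,n^{-\rk\Gamma}\,q^{-\sum w_e\ell_e}.$$
We need only consider placements that satisfy \eqref{equation:valence} and have $\Phi\ge\Phi_0$. Summing by \eqref{equation:templates} gives \eqref{equation:value}.
\end{proof}

\section{Surfaces of small genus}

In this section we bound the number of reduced surface diagrams of each genus $g=O(n/\log n)$.

\subsection{Bounding the number of faces}

We use the separator theorem of Gilbert--Hutchinson--Tarjan \cite{GHT}: a graph with $x$ vertices embedded in $S_g$ has a set of $O(\sqrt{(g+1)x})$ vertices whose removal leaves no component with more than $2x/3$ vertices.

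\begin{lemma}[Few faces]\label{lemma:faces}
There is $M=M(k,D,C)$ such that, with overwhelming probability, every reduced surface diagram of genus $g\le Cn/\log n$ has at most $M$ faces.
\end{lemma}

\begin{proof}
Assume the conclusion of Lemma~\ref{lemma:matching} with $\eta=\theta/4$. Consider a reduced diagram with $m$ faces. Its $1$-skeleton has at most $6g+3m$ arcs. Give an arc of length $l$ the weight $\max(0,l-A\log n)$. For a nonempty set $P$ of faces, let $f(P)$ be the total weight of the arcs with both sides in $P$, divided by $n|P|$. If $|P|\le n^2$ then $f(P)\le D+\eta$.

If $|P|>n^2$, apply the separator theorem to the adjacency graph of $P$. Each removed face meets arcs of total weight at most $n$. So some component $P'$ of the remainder has
$$|P'|\le2|P|/3\qquad\text{and}\qquad f(P)\le f(P')+O\bigl(\sqrt{(g+1)/|P|}\bigr).$$
Repeat until at most $n^2$ faces are left. The errors are bounded by a geometric series with sum $O(\sqrt{g+1}/n)=o(1)$. Hence $f(P)\le D+2\eta$ for every $P$. Taking all the faces gives
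$$mn/2-(6g+3m)A\log n\le(D+2\eta)mn.$$
Since $1/2-D-2\eta=\theta/2$ and $g\log n\le Cn$, this bounds $m$.
\end{proof}

\subsection{Counting diagrams}

\begin{proposition}[Few diagrams]\label{proposition:few}
Fix $C,\eta>0$. With overwhelming probability, for every $0\le g\le Cn/\log n$ there are at most $n^{2(g-g_0)}e^{\eta n}$ reduced surface diagrams of genus $g$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lemma:faces} we need only count diagrams with $m\le M$ faces. Let $s$ be the number of different indices of relators that occur.

Suppose first that $s\ge\nu$. Apply Lemma~\ref{lemma:cellulations} to the cellulation by arcs, and then choose the arc lengths and the base vertices and directions of the faces. This gives at most $n^{2g}e^{o(n)}$ gluings. In a reduced diagram each of the $sn$ positions is identified with another one, so the positions fall into at most $sn/2$ classes. The expected number of diagrams is therefore at most
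$$n^{2g}e^{o(n)}\,R^sq^{-sn/2}\le n^{2(g-g_0)}e^{o(n)}.$$

In the remaining case $n$ is odd and all faces are labeled by one relator $r$. The number $mn$ of sides is even, so $m$ is even. Group the faces into twins, lying over $m/2$ copies of the circle labeled $r$. We obtain a twin gluing with $B=2g-2+m$ and a quotient graph $\Gamma$. Put $\rho=-\chi(\Gamma)$.

Let $\Gamma_1$ be the further quotient in which all the circles are identified. It has $c$ edges and rank $b$, say, and these numbers depend only on the gluing. We can obtain $\Gamma_1$ from $\Gamma$ by identifying the base vertices of the circles and then folding their edges together one after another. Folds do not increase rank, so $b\le\rho+M=O(n/\log n)$. Since the diagram is reduced, $\Gamma_1$ gives a double reading of $r$ of size $(c,b)$.

By Theorem~\ref{theorem:double}, the probability that some relator has a double reading of a given size $(c,b)$ is at most $q^{Dn-c}n^be^{o(n)}$. There are at most $n^2$ sizes. So with overwhelming probability the only gluings that occur are those with
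$$q^c\le q^{Dn}n^{\rho+M}e^{\eta n/2}.$$
A random word fits such a gluing with probability at most $2q^{c-n}$. By Theorem~\ref{theorem:twin}, the expected number of diagrams with these gluings is at most
$$\sum_\rho n^{B-\rho}e^{o(n)}\cdot q^{Dn}\cdot q^{Dn-n}n^{\rho+M}e^{\eta n/2}\le n^{2g}q^{(2D-1)n}e^{\eta n/2+o(n)}.$$
Since $\nu=2$, this is $n^{2(g-g_0)}e^{\eta n/2+o(n)}$. Apply Markov's inequality, and take a union bound over $g$.
\end{proof}

\section{Blocks and chains}

We now build the surfaces. They are assembled from \emph{blocks}, each of which is a surface with one face and two boundary circles. No relators appear in this section.

\subsection{Blocks}

Put $\lambda=\lfloor n/\sqrt{\log n}\rfloor$, so that $\lambda=o(n)$ and $n/\log n=o(\lambda)$. A \emph{type} is a triple $(h,a,a')$, where $h$ is an integer lying between two fixed positive multiples of $n/\log n$, and $a,a'\in\{2\lambda,2\lambda+1\}$ satisfy $a+a'\equiv n\pmod2$.

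A \emph{fatgraph} is a graph with a cyclic order at each vertex, so that it thickens to an oriented surface with boundary. Start with a trivalent fatgraph of genus $h$ with one boundary component and a distinguished oriented edge. By a formula of Walsh--Lehman \cite{WL} (see \cite{Chapuy}, \S~6.2), the number of these is
$$\frac{2(6h-3)!}{12^h\,h!\,(3h-2)!}=h^{2h}e^{O(h)}=n^{2h}e^{o(n)}.$$
At two interior points of the distinguished edge, on its left, attach a \emph{stem} ending in a \emph{loop}, in such a way that each loop bounds a new boundary component by itself. The result is trivalent and has $-\chi=2h+1$. It has two loops and $6h+1$ other edges.

Subdivide the loops to have lengths $a$ and $a'$. Subdivide the other edges, by some fixed rule, into arcs whose lengths are as equal as possible and sum to $(n-a-a')/2$. The third boundary component, which we call the \emph{long boundary}, now has length $n$. We base it at the corner preceding the first stem. We call this object a \emph{shape}. Its arcs other than the loops have length at least a fixed multiple of $\log n$, and at most
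$$\ell=\lceil n/(12h+2)\rceil=O(\log n).$$

\begin{definition}
A \emph{block} of type $(h,a,a')$ is a shape with a folded labeling in which the two short boundary components read $x_1^a$ and $x_1^{-a'}$. Its \emph{word} is the label of the long boundary, an element of $W_n$.
\end{definition}

Choose three distinct outgoing letters at each trivalent vertex, compatibly with the labels on the loops. Every other arc of length $l$ can then be completed in at least $q^{l-3}$ ways. So each shape has
\begin{equation}\label{equation:labelings}
q^{(n-a-a')/2+O(h)}
\end{equation}
labelings, and the set $\BB$ of blocks of a given type has size $n^{2h}q^{n/2}e^{o(n)}$.

\subsection{Blocks with the same word}

Let $Z(r)$ be the number of blocks in $\BB$ with word $r$.

\begin{lemma}[Second moment]\label{lemma:second}
We have
$$\sum_{r\in W_n}Z(r)^2\le|\BB|^2\,e^{o(n)}\max\bigl(q^{-n},\,n^{-2h}q^{-n/2}\bigr).$$
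\end{lemma}

\begin{proof}
Take an ordered pair of blocks with the same word. Cap off all their boundary components by polygons, and declare corresponding polygons to be twins. This is a twin gluing over three circles, with $B=4h+2$. Let $\Gamma$ be its quotient graph, and let $\rho=-\chi(\Gamma)\le2h+1$.

The first block maps onto $\Gamma$ preserving labels. As the block is folded, the map is locally injective. So trivalent vertices go to vertices of valence at least three, and the image of each arc is a concatenation of arcs of $\Gamma$. Now $\Gamma$ has at most $3\rho$ arcs, and each of them either has length at most $\ell$ or lies in the image of a loop. Hence $\Gamma$ has at most $3\rho\ell+a+a'$ edges, and at most $q^{3\rho\ell}e^{o(n)}$ words fit the gluing.

The gluing and the word determine the pair of blocks. By Theorem~\ref{theorem:twin},
$$\sum Z(r)^2\le e^{o(n)}\max_{0\le\rho\le2h+1}n^{4h-\rho}q^{3\rho\ell}.$$
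The maximum is attained at an endpoint, and $3(2h+1)\ell=n/2+o(n)$. So the sum is at most $e^{o(n)}\max(n^{4h},n^{2h}q^{n/2})$, as required.
\end{proof}

\subsection{Rigidity}

A \emph{window} of a block is a subpath of the long boundary of length $\lambda$, in either direction, that uses no edge of a loop. A block is \emph{rigid} if no immersed path in it has the label of a window, other than that window itself. Two blocks \emph{conflict} if a window of one has the same label as an immersed path in the other. A \emph{kit} is a list of at most three blocks. It is \emph{good} if its blocks are rigid and no two conflict.

\begin{lemma}[Most kits are good]\label{lemma:good}
Blocks of at most three given types, chosen uniformly and independently, form a good kit with probability $1-O(q^{-\lambda/5})$.
\end{lemma}

\begin{proof}
Condition on the shapes. Each has $e^{O(n/\log n)}$ immersed paths of length $\lambda$, so we may fix a window $\alpha$ and another path $\alpha'$. The window covers at least $\lambda/2$ different edges. Order the edges outside the loops arc by arc. If the labels of $f$ of these edges are prescribed functions of earlier labels, then at most $q^{(n-a-a')/2-f+O(h)}$ labelings remain. By \eqref{equation:labelings}, such an event has probability at most $q^{-f+O(n/\log n)}$.

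If $\alpha'$ lies in another block, condition on that block and take $f\ge\lambda/2$.

Suppose instead that $\alpha'\ne\alpha$ lies in the same block and has the same label. The two paths never cross the same edge at the same step, since in a folded graph they would then coincide. So equality of their labels ties every edge of $\alpha$ to a different edge. In each resulting equivalence class, all edges outside the loops are determined by earlier labels, except possibly one; and there is no exception if the class meets a loop. Thus $f\ge\lambda/4$. The lemma follows since $n/\log n=o(\lambda)$.
\end{proof}

\subsection{Chains}

Attaching an $n$-gon along the long boundary turns the graph of a block into an oriented surface of genus $h$, bounded by the two loops. Take a cyclic sequence of one or more copies of blocks from a kit, in which the second loop of each has the same length as the first loop of the next. Glue these loops together, preserving labels, so that the two stems arrive at distance $\lambda$ from each other. We call the result a \emph{chain}.

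A chain is a closed oriented surface of genus $1+\sum h$, where the sum is over the copies used. Its $1$-skeleton is folded, because no stem leaves a loop with the label $x_1^{\pm1}$. Each glued loop is cut into two arcs of length $\lambda$ or $\lambda+1$ by two trivalent vertices.

Let $\LL$ consist of the labels of all immersed paths of length at most $n$ in all chains from the kit, together with all subwords of the cyclic words of the kit and their inverses. Such a path makes a bounded choice at each of $O(n/\log n)$ trivalent vertices, namely which way to turn and which block to enter. Hence
\begin{equation}\label{equation:thin}
|\LL|=e^{o(n)}.
\end{equation}

\begin{lemma}[Long subwords]\label{lemma:long}
For a good kit the following hold.
\begin{enumerate}
\item No word of length $20\lambda$ occurs twice in the cyclic words of the kit and their inverses.
\item Suppose an immersed path $\alpha$ in a chain has length at least $20\lambda$, and is labeled by a subword of one of these cyclic words $r^{\pm1}$. Then $\alpha$ runs along the boundary of a face labeled $r$, and reads that same occurrence.
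\end{enumerate}
\end{lemma}

\begin{proof}
A subpath of a long boundary of length $20\lambda$ meets the loops in at most two intervals, of total length at most $4\lambda+2$. So it contains a subpath $\beta$ of length $4\lambda$ that uses no edge of a loop.

For (1), take a window in the first occurrence. The corresponding part of the second occurrence is an immersed path with the same label, so it is the same path in the same block. This path passes through a trivalent vertex, and the boundary passes each corner only once. So the occurrences coincide.

For (2), let $\alpha'$ be the part of $\alpha$ corresponding to $\beta$. By rigidity, its label does not contain $x_1^{\pm\lambda}$. So $\alpha'$ does not cross a whole arc of a glued loop. After discarding its first and last $\lambda$ edges we are left with a path in a single copy of a block. Since the kit is good, this is a copy of the block with word $r$, and the first $\lambda$ remaining edges form the corresponding window. The $1$-skeleton is folded, so all of $\alpha$ follows the boundary of this face.
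\end{proof}

\section{Random groups}

A \emph{realization} is a kit together with distinct indices $i_j$ such that $r_{i_j}$ is the word of the $j$th block. We call these relators \emph{special}, and the others \emph{ordinary}. A realization is \emph{certified} if the kit is good and the ordinary relators satisfy the conclusion of Lemma~\ref{lemma:matching}, with $\eta=\theta/4$ and the set $\LL$ of the kit.

In the next two subsections we assume the conclusions of Theorem~\ref{theorem:ollivier}, and let $S$ be a chain from a certified realization. Let $Y$ be its $1$-skeleton, and let $\widetilde Y$ be the $1$-skeleton of its universal cover. The map $S\to K$ induces a map $\phi:\widetilde Y\to X$, whose image we call $T$.

\subsection{van Kampen disks}

\begin{lemma}[Detours are long]\label{lemma:detour}
Fix $C'$, and let $n$ be large. Let $u,v$ be vertices of $\widetilde Y$ at distance at most $C'n$. Let $\sigma$ be an embedded path in $X$ from $\phi(u)$ to $\phi(v)$, of length at most $C'n$. Then at most
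$$\theta^{-1}\bigl(|\sigma|-d_X(\phi(u),\phi(v))\bigr)$$
edges of $\sigma$ lie outside $T$. If $\sigma$ is geodesic, it is the image of a path from $u$ to $v$.
\end{lemma}

\begin{proof}
Choose an immersed path $\gamma$ from $u$ to $v$, and a van Kampen diagram $\Delta$ with boundary $\phi(\gamma)\sigma^{-1}$, so that the number $m$ of faces is as small as possible over all choices of both. Then $\Delta$ is reduced, and $m\le2C'/\theta$ by Theorem~\ref{theorem:ollivier}. Both paths have reduced labels. So if $m=0$ then $\sigma=\phi(\gamma)$, and we are done.

Suppose $m\ge1$. The $1$-skeleton of $\Delta$ has rank $m$, and only the two endpoints of $\gamma$ can have valence one. We cut it at these endpoints and at the vertices of valence at least three, obtaining $O(m)$ arcs.

An arc between two special faces has length less than $20\lambda$, by Lemma~\ref{lemma:long}(1). The same is true of an arc between a special face and $\gamma$. Otherwise, by Lemma~\ref{lemma:long}(2), this arc runs along an identically labeled face of the universal cover of $S$. We could then push $\gamma$ across that face and tighten it, removing a face from $\Delta$.

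Let $\Delta$ have $m'$ ordinary faces and $m''$ special ones. Write $l_{xy}$ for the total length of the arcs with $x$ on one side and $y$ on the other. Here $x$ and $y$ can be $o$ (an ordinary face), $s$ (a special face), $\gamma$ or $\sigma$. Then
$$m'n=2l_{oo}+l_{os}+l_{o\gamma}+l_{o\sigma},\qquad m''n=2l_{ss}+l_{os}+l_{s\gamma}+l_{s\sigma},$$
and we have just seen that $l_{ss}+l_{s\gamma}=o(n)$. The arcs of kinds $oo$, $os$ and $o\gamma$ form a matching on the ordinary faces, in which the last two kinds are single. There are boundedly many arcs, so certification and \eqref{equation:thin} give
$$l_{oo}+l_{os}+l_{o\gamma}\le(D+\theta/4)m'n+o(n).$$
It follows that
$$l_{o\sigma}-l_{o\gamma}-l_{os}\ge\tfrac32\theta m'n-o(n),\qquad l_{s\sigma}-l_{s\gamma}+l_{os}\ge m''n-o(n).$$

Since $\sigma$ is embedded, each of its edges either borders a face or is shared with $\gamma$. So $|\sigma|=l_{o\sigma}+l_{s\sigma}+l_{\gamma\sigma}$, and at most $mn$ edges of $\sigma$ lie outside $T$. The edges of $\Delta$ that $\gamma$ crosses exactly once contain a path between its endpoints. So $d_X(\phi(u),\phi(v))\le l_{o\gamma}+l_{s\gamma}+l_{\gamma\sigma}$. Adding the last two displayed inequalities, we obtain
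$$|\sigma|-d_X(\phi(u),\phi(v))\ge\tfrac32\theta mn-o(n)\ge\theta mn.$$
This proves the first assertion, and shows that $m=0$ if $\sigma$ is geodesic.
\end{proof}

\subsection{Convexity}

We recall from \cite{BH}, III.H.1.13, that in a $\delta$-hyperbolic space a $12\delta$-local geodesic is a $(2,2\delta)$-quasigeodesic, and that every geodesic between its endpoints lies in its $3\delta$-neighborhood.

\begin{proposition}[Chains are convex]\label{proposition:convex}
The map $\phi$ is an embedding, and $T$ contains every geodesic of $X$ between two of its vertices. In particular $\pi_1(S)$ injects in $G$ with quasiconvex image $H$. Moreover, $T$ meets every convex subgraph $T'\subset X$ on which $H$ acts cocompactly.
\end{proposition}

\begin{proof}
By Lemma~\ref{lemma:detour}, geodesics of $\widetilde Y$ map to $12\delta$-local geodesics. Therefore
$$d_{\widetilde Y}(u,v)\le2d_X(\phi(u),\phi(v))+4\delta.$$
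So the lemma applies whenever $|\sigma|=O(n)$. Taking $\sigma$ to be a constant path shows that $\phi$ is injective on vertices. Since $Y$ is folded, $\phi$ is an embedding.

Let $\kappa=\lceil12\delta(1+1/\theta)\rceil+1$, which is $O(n)$. We claim that a geodesic $\beta$ of length $\kappa$, whose endpoints are vertices within $3\delta$ of $T$, has an edge in $T$. Join its endpoints to $T$ by paths of length at most $3\delta$, and extract from the concatenation an embedded path $\sigma$ with the same ends. These ends are at least $\kappa-6\delta$ apart, and $|\sigma|\le\kappa+6\delta$. By the lemma, at most $12\delta/\theta$ edges of $\sigma$ lie outside $T$. But at least $\kappa-12\delta$ edges of $\sigma$ lie in $\beta$. The claim follows.

A geodesic between two vertices of $T$ stays within $3\delta$ of $T$. By the claim, it returns to $T$ at intervals of length $O(n)$. By the lemma, it lies in $T$ between these returns. So $T$ is convex.

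Finally, $T$ and $T'$ are unbounded and at finite Hausdorff distance. Quadrilaterals are $2\delta$-slim and $T$ is convex, so the middle of a sufficiently long geodesic in $T'$ lies within $2\delta$ of $T$. By the claim it meets $T$.
\end{proof}

\subsection{Surfaces in random groups}

It remains to find the words of the blocks among the relators.

\begin{theorem}[Genus Threshold]\label{theorem:main}
Fix $k\ge2$, $0<D<1/2$ and $\epsilon,C>0$. With overwhelming probability the following hold for all $g$ simultaneously.
\begin{enumerate}
\item If $g\le(1-\epsilon)g_0$, every homomorphism $\pi_1(S_g)\to G$ lifts to $F_k$.
\item If $g\ge(1+\epsilon)g_0$, then $G$ has a quasiconvex, homologically essential subgroup isomorphic to $\pi_1(S_g)$.
\item If $(1+\epsilon)g_0\le g\le Cn/\log n$, the number of conjugacy classes of subgroups isomorphic to $\pi_1(S_g)$ lies between $n^{2(g-g_0)}e^{-\epsilon n}$ and $n^{2(g-g_0)}e^{\epsilon n}$. So does the number of quasiconvex ones.
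\end{enumerate}
\end{theorem}

\begin{proof}
For small $\eta$, the bound in Proposition~\ref{proposition:few} is less than $1$ when $g\le(1-\epsilon)g_0$. So there are no reduced diagrams of such genus, and (1) follows from Lemma~\ref{lemma:diagram}. The same two results give the upper bound in (3).

\smallskip\noindent\emph{Finding realizations.}
Put $h_0=\lceil(1+\epsilon/2)g_0/\nu\rceil$. Increasing $C$ if necessary, assume $3h_0\le Cn/\log n$. We use the types with $h_0\le h\le Cn/\log n$.

Divide the indices $1,\dots,R$ into three nearly equal sets $I_1,I_2,I_3$. Fix a list of at most three types. For the $j$th type, write $h_j$, $\BB_j$ and $Z_j$ for the genus, the set of blocks and the counting function. The number of realizations with these types and with $i_j\in I_j$ is $\prod N_j$, where $N_j=\sum_{i\in I_j}Z_j(r_i)$. The mean of $N_j$ is
$$\mu_j=|I_j|\,|\BB_j|/|W_n|=n^{2h_j}q^{(D-1/2)n}e^{o(n)}.$$
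By Lemma~\ref{lemma:second},
$$\frac{\Var N_j}{\mu_j^2}\le\frac{|W_n|\sum_rZ_j(r)^2}{|I_j|\,|\BB_j|^2}\le e^{o(n)}\max\bigl(q^{-Dn},\,q^{(1/2-D)n}n^{-2h_j}\bigr).$$
This is exponentially small, because $D>0$ and $h_j\ge h_0$. So $N_j\ge\mu_j/2$, except with exponentially small probability.

Each choice of kit and indices is a realization with the same probability. Conditioned on this event, the ordinary relators are independent and uniform, and $\LL$ is fixed. By Lemmas~\ref{lemma:good} and~\ref{lemma:matching}, the expected number of realizations that are not certified is $O(q^{-\lambda/5})\prod\mu_j$. So with probability $1-O(q^{-\lambda/5})$ there are at least $\frac1{16}\prod\mu_j$ certified realizations. There are $O(n^3)$ lists of types, so with overwhelming probability this holds for all of them. Note that each $\mu_j$ is exponentially large.

\smallskip\noindent\emph{Every genus.}
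Let $g\ge(1+\epsilon)g_0$. Then $g-1\ge\nu h_0$, so we can write
$$g-1=(\nu s-1)h_0+h'\qquad\text{with } s\ge1\text{ and }h_0\le h'<3h_0.$$
If $n$ is even, take a certified realization with types $(h_0,2\lambda,2\lambda)$ and $(h',2\lambda,2\lambda)$. Form a chain from $s-1$ copies of the first block and one copy of the second.

If $n$ is odd, use the types $(h_0,2\lambda,2\lambda+1)$, $(h',2\lambda,2\lambda+1)$ and $(h_0,2\lambda+1,2\lambda)$. Take $s-1$ copies of the first block and one copy of the second, and alternate them with $s$ copies of the third.

In both cases the chain has genus $g$, and Proposition~\ref{proposition:convex} applies. All its faces map to $K$ with positive degree, so its class in $H_2(K)=H_2(G)$ is nonzero. This proves (2).

\smallskip\noindent\emph{Counting subgroups.}
Let $(1+\epsilon)g_0\le g\le Cn/\log n$. If $n$ is even, use the single type $(g-1,2\lambda,2\lambda)$. If $n$ is odd, use $(h_0,2\lambda,2\lambda+1)$ and $(g-1-h_0,2\lambda+1,2\lambda)$. There are at least
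$$n^{2(g-1)}q^{\nu(D-1/2)n}e^{-o(n)}=n^{2(g-g_0)}e^{-o(n)}$$
certified realizations. Each gives a chain of genus $g$ with $\nu$ faces, and hence a quasiconvex subgroup. It remains to show that at most $e^{o(n)}$ realizations give the same conjugacy class.

Fix one such chain, with $1$-skeleton $Y$, convex subgraph $T$ and subgroup $H$. Suppose that another, with $1$-skeleton $Y'$, gives a conjugate subgroup. After a translation, its convex subgraph $T'$ is $H$-invariant, with $T'/H=Y'$. By Proposition~\ref{proposition:convex}, $T\cap T'$ is nonempty. It is convex, hence connected, and it is $H$-invariant. So $(T\cap T')/H$ is a common connected subgraph of $Y$ and $Y'$ whose fundamental group maps onto $H$. Its core $Y_0$ therefore has rank at least $2g$.

Both $Y$ and $Y'$ have rank $2g+\nu-1\le2g+1$. So each is obtained from $Y_0$ by adding at most two arcs, of length at most $\lambda+1$. Given $Y$, there are thus $e^{o(n)}$ possibilities for the labeled graph $Y'$. The kit is recovered from $Y'$, the cyclic orders at its $O(n/\log n)$ trivalent vertices, and the order, base vertices and loops of the faces. These data also have $e^{o(n)}$ possibilities. Since the relators are distinct, the kit determines the indices. This proves the lower bound in (3).
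\end{proof}

\end{document}
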